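\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{questions}{Questions}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mcc}{\mathcal C}
\newcommand{\mcd}{\mathcal D}
\newcommand{\mch}{\mathcal H}
\newcommand{\mcl}{\mathcal L}
\newcommand{\mco}{\mathcal O}
\newcommand{\mcr}{\mathcal R}
\newcommand{\mcs}{\mathcal S}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfg}{\mathbf g}
\newcommand{\bfu}{\mathbf u}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
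\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}

\title{On the asymptotic freeness of quantum observables at the Ehrenfest time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We evolve Berezin--Toeplitz observables on a closed K\"ahler manifold by the quantization of a Hamiltonian flow driven by finitely many white noises. We prove that the evolved and the initial observables are classically independent before the time $\lambda^{-1}\log k$, and free after it. Here $1/k\to0$ is the Planck constant and $\lambda$ is the top Lyapunov exponent. In particular, this is the time at which the principal angles between two spectral subspaces stop concentrating at $0$ and $\frac\pi2$ and take on the distribution of a random pair of subspaces.
\end{abstract}

\tableofcontents

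\section{Introduction}

Let $(M,\omega)$ be a closed connected K\"ahler manifold with a prequantum line bundle $L$, and let $\mu$ be its Liouville probability measure. Let $T_k:C(M)\to\End(\mch_k)$, where $\mch_k=H^0(M,L^k)$, be the Berezin--Toeplitz quantization. We write $\tr$ for the normalized trace, and $\Vert A\Vert_2^2=\tr(AA^*)$. When $M=S^2$, the space $\mch_k$ has dimension $n=k+1$, and the coordinate functions are quantized by multiples of the spin operators $J_1,J_2,J_3$.

Shabtai \cite{S1} compared spectral projections of spin operators with random projections, and found a sharp contrast. All but $\mco(\log n)$ of the principal angles between the positive spectral subspaces of $J_1$ and $J_3$ are close to $0$ or $\frac\pi2$. The angles between two random subspaces are spread out according to the Jacobi law \cite{collins}. Both behaviors are general. Spectral projections of two Toeplitz operators commute asymptotically in the norm $\Vert\cdot\Vert_2$ (see \cite[Section 2.2]{S2}, and \cite{DL,MZ} for finer asymptotics in the Schr\"odinger setting). Conjugation by a Haar distributed unitary, on the other hand, makes two matrices asymptotically free \cite{voiculescu}. Dynamics offers a way to pass from one situation to the other.

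\begin{questions} Let $P,Q$ be spectral projections of quantum observables, and let $U_t$ quantize a chaotic Hamiltonian flow.
\begin{enumerate}
\item Does the pair $P$, $U_tQU_t^*$ come to behave like a random pair of projections?
\item If so, at what time?
\end{enumerate}
\end{questions}

Physicists expect chaotic evolution to make observables free \cite{FKP}. This has been studied numerically for the kicked top \cite{VP} and for other quantum maps \cite{GGW}. Formal semiclassical arguments place the saturation of the four-point function at the Ehrenfest time \cite{RUR}. The rigorous results on freeness that we know of concern evolutions with no classical limit, such as those generated by Wigner matrices \cite{CES}, unitary Brownian motion \cite{biane} or random circuits \cite{BHH}. On the semiclassical side, Egorov's theorem holds up to a multiple of $\log k$ \cite{BR}. The results of \cite{ER,IV} on randomly perturbed systems describe the long time evolution of a single state. They do not treat products of observables taken at two different times.

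We answer both questions for Hamiltonians which are perturbed by white noise. The noise is classical, finite dimensional, independent of $k$, and may be arbitrarily weak.

\subsection{Main results}

Let $X_0,\dots,X_d$ be $k$ times self-adjoint Toeplitz operators with principal symbols $F_0,\dots,F_d$. For instance, $X_\alpha=kT_k(F_\alpha)$. Let $\xi_\alpha=\{F_\alpha,\cdot\}$, and let $W^1,\dots,W^d$ be independent Brownian motions. The quantum and classical evolutions start at the identity and solve the Stratonovich equations
\begin{equation*}
dU_t=-i\Big(X_0\,dt+\sum_{\alpha=1}^dX_\alpha\circ dW^\alpha_t\Big)U_t,\qquad
d\varphi_t=\xi_0(\varphi_t)\,dt+\sum_{\alpha=1}^d\xi_\alpha(\varphi_t)\circ dW^\alpha_t.
\end{equation*}
Let $\mfg$ be the smallest Lie subalgebra of $C^\infty(M,\RR)$ which contains $1,F_1,\dots,F_d$ and is stable under $\xi_0$. Throughout the paper we assume a H\"ormander condition:
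\begin{itemize}
\item[(H)] At any finite set of points of $M$, arbitrary $2$-jets are realized by an element of $\mfg$.
\end{itemize}
The top Lyapunov exponent $\lambda=\lim_{t\to\infty}\frac1t\log\Vert D\varphi_t(x)\Vert$ is then almost surely constant, and positive (Remark \ref{positive}).

Let $\mcc=C(M)*C(M)$ be the full unital free product. In a \emph{word} $w=f_1f_2\cdots f_{2m}$, the \emph{letters} $f_i$ are taken from the first copy of $C(M)$ when $i$ is odd, and from the second copy when $i$ is even. A letter is \emph{centered} if $\mu(f_i)=0$. An alternating product of centered letters is \emph{reduced}. Classical independence is described by the trace
\[\tau_\otimes(w)=\mu(f_1f_3\cdots f_{2m-1})\,\mu(f_2f_4\cdots f_{2m}).\]
Freeness is described by the tracial state $\tau_*$ which vanishes on all reduced words. We compare these with the random numbers
\[\tau_{k,t}(w)=\tr\big(T_k(f_1)\,U_tT_k(f_2)U_t^*\cdots T_k(f_{2m-1})\,U_tT_k(f_{2m})U_t^*\big).\]

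\begin{theorem}\label{main} Let $t_k\to\infty$, and let $w$ be any word.
\begin{enumerate}
\item[(a)] If $\limsup\frac{t_k}{\log k}<\frac1\lambda$, then $\tau_{k,t_k}(w)\to\tau_\otimes(w)$ in probability.
\item[(b)] If $\liminf\frac{t_k}{\log k}>\frac1\lambda$ and $t_k=k^{o(1)}$, then $\tau_{k,t_k}(w)\to\tau_*(w)$ in probability.
\end{enumerate}
\end{theorem}

Thus words of all lengths change their behavior at the same time, and this time is determined by the classical flow.

\begin{conclusion}\label{angles} Let $P=\mathbf 1_I(T_k(a))$ and $Q=\mathbf 1_{I'}(T_k(b))$, where $a,b\in C^\infty(M,\RR)$ and $I,I'$ are intervals with $\mu(a\in\partial I)=\mu(b\in\partial I')=0$. Denote $p=\mu(a\in I)$ and $q=\mu(b\in I')$, and assume for simplicity that $0<p\le q\le1-p$. The empirical distribution of the eigenvalues of $PU_{t_k}QU_{t_k}^*P$ on the range of $P$ converges in probability. In case (a) the limit is $(1-q)\delta_0+q\delta_1$. In case (b) it is the Jacobi law
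\[\frac{\sqrt{(u_+-u)(u-u_-)}}{2\pi p\,u(1-u)}\,\mathbf 1_{[u_-,u_+]}\,du,\qquad u_\pm=\Big(\sqrt{q(1-p)}\pm\sqrt{p(1-q)}\Big)^2.\]
\end{conclusion}

The usual route to freeness for random circuits is a spectral gap for $\EE\,U_t^{\otimes m}\otimes\overline U_t^{\otimes m}$. The resulting time bound grows with the length of the word, so we argue differently, in two steps.

A \emph{limit trace} is a pointwise limit of $\EE\,\tau_{k_j,t_j}$ along a sequence with $k_j\to\infty$. For $\beta>0$, let $\mcs_\beta$ be the set of limit traces along sequences with $\liminf t_j/\log k_j\ge\beta$ and $t_j=k_j^{o(1)}$. Given a tracial state $\tau$ on $\mcc$ and a letter $b$ in the second copy, the formula
\[\int a(x)a'(y)\,d\mu_{\tau,b}(x,y)=\tau(a\,b\,a'\,\bar b)\]
defines a positive measure $\mu_{\tau,b}$ on $M\times M$. The first step locates this measure relative to the diagonal $\Gamma\subset M\times M$.

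\begin{theorem}\label{separation} Let $b\in C^\infty(M)$.
\begin{enumerate}
\item[(a)] If $\tau$ is a limit trace along a sequence with $\limsup\frac{t_j}{\log k_j}<\frac1\lambda$, then $\mu_{\tau,b}$ is supported on $\Gamma$.
\item[(b)] For each $\beta>\frac1\lambda$ there are $C,\varepsilon>0$, independent of $b$, such that if $b$ is centered, then
\[\mu_{\tau,b}\{\dist(x,y)<\delta\}\le C\delta^\varepsilon\Vert b\Vert_{L^2}^2\quad\text{for all }\tau\in\mcs_\beta,\ \delta>0.\]
\end{enumerate}
\end{theorem}

This determines the limits of words with four letters. The second step shows that longer words require no further time on the scale $\log k$. Let $\psi_s$ be a copy of $\varphi_s^{-1}$ which is independent of $\varphi_s$. For a word $w$, let $w^s$ be the random word obtained by composing the odd letters with $\varphi_s$ and the even letters with $\psi_s$.

\begin{theorem}\label{rigidity} Let $\mcs$ be a set of tracial states on $\mcc$ with the following properties.
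\begin{enumerate}
\item[(i)] Every $\tau\in\mcs$ agrees with $\tau_*$ on words with four letters.
\item[(ii)] For every $\tau\in\mcs$ and $s>0$ there is $\tau'\in\mcs$ such that $\tau(w)=\EE\,\tau'(w^s)$ for all words $w$.
\end{enumerate}
Then $\mcs\subset\{\tau_*\}$.
\end{theorem}

The proof of Theorem \ref{separation} is a quantum counterpart of the analysis of the two-point motion near the diagonal by Baxendale and Stroock \cite{BS}. It uses an elementary form of second microlocalization along a Lagrangian submanifold (cf.\ \cite{VW}). The proof of Theorem \ref{rigidity} compresses words by partitions of unity with small supports, an idea which goes back to Popa \cite{popa}.

\subsection{Examples}

\begin{example} On $S^2$, take $X_0=\frac1nJ_3^2$, $X_1=J_1$ and $X_2=J_2$. This is a top in a fluctuating transverse field. The algebra $\mfg$ contains the linear functions, so it is invariant under rotations. The bracket $\{x_3^2,(x_1+ix_2)^l\}$ is a non-zero spherical harmonic of degree $l+1$ for $l\ge1$. Hence $\mfg$ contains all polynomials, and (H) holds. Let $P,Q$ be the positive spectral projections of $J_3,J_1$, as in \cite{S1}. By Conclusion \ref{angles}, the principal angles concentrate at $0$ and $\frac\pi2$ before the time $\lambda^{-1}\log n$. After it they are uniformly distributed in $[0,\frac\pi2]$.
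\end{example}

\begin{example} On $S^2$, take $X_0=0$ and use eight noises: $J_1,J_2,J_3$, and $\frac1n\sum E_{ij}J_iJ_j$, where $E$ runs over an orthonormal basis of the real symmetric traceless $3\times3$ matrices. The vector field of the last operator is $\pm(Ex)\times x$. By isotropy, $\log|D\varphi_tv|$ is a Brownian motion with drift $\lambda$ and variance $\sum_EE_{12}^2=\frac12$ per unit time. Preservation of area gives $\EE|D\varphi_tv|^{-2}=1$ for unit vectors $v$, so that $\lambda=\frac12$. The transition therefore takes place at the time $2\log n$.
\end{example}

\begin{example} Condition (H) can be met on every $M$, whatever $F_0$ is. Let the span of $F_1,\dots,F_d$ contain the polynomials of degree at most $2$ in the coordinates of an embedding of $M$. Let it also contain extensions of the polynomials of degree at most $3$ in each chart of a finite Darboux atlas. The latter generate all polynomials in the chart, so $\mfg$ realizes all finite jets at any single point. Given distinct $x_1,\dots,x_q$, choose a linear function $a$ of the embedding which separates them and has $da(x_1)\ne0$. Since $\ad(a^2)=2a\ad(a)$, we have $p(a)\ad(a)^{3q}g\in\mfg$ for $g\in\mfg$ and every polynomial $p$ of degree at most $3q$. Suitable $p,g$ give any $2$-jet at $x_1$ and the zero jet at $x_2,\dots,x_q$.
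\end{example}

\section{Preliminaries on random Hamiltonian flows}

\subsection{The classical flow}

The maps $\varphi_t$ are symplectomorphisms. All derivatives of $\varphi_t^{\pm1}$ have moments of all orders, locally uniformly in $t$ \cite{kunita}. For a function $F$ on $M^q$, denote
\[S_tF(x_1,\dots,x_q)=\EE\,F(\varphi_t(x_1),\dots,\varphi_t(x_q)).\]
This semigroup preserves $C^\infty(M^q)$. Its generator is $\mcl=\xi_0+\frac12\sum_{\alpha\ge1}\xi_\alpha^2$, with the vector fields acting diagonally. Replacing $\varphi_t$ by $\psi_t$ gives the adjoint semigroup $S_t^*$, in which $\xi_0$ changes sign. Let $M^{(q)}\subset M^q$ be the set of tuples of distinct points. It is connected, since $\dim M\ge2$.

\begin{lemma}\label{mixing} If $F\in C^\infty(M^q)$ has mean zero, then $S_tF$ and $S_t^*F$ tend to $0$ as $t\to\infty$, both in $C^\infty_{\mathrm{loc}}(M^{(q)})$ and in $L^2(M^q)$.
\end{lemma}
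\begin{proof}
The function $u=S_tF$ is bounded and solves $(\partial_t-\mcl)u=0$. By (H), the Hamiltonian vector fields of $\mfg$ span the tangent spaces of $M^{(q)}$, so this equation is hypoelliptic there \cite{hormander}. Hence the time translates of $u$ are precompact in $C^\infty_{\mathrm{loc}}$. The fields preserve volume, so
\[\int_0^\infty\sum_{\alpha\ge1}\Vert\xi_\alpha u\Vert_{L^2}^2\,dt\le\Vert F\Vert_{L^2}^2.\]
Any limit of translates as $t\to\infty$ is therefore annihilated by $\xi_1,\dots,\xi_d$ and by $\partial_t-\xi_0$. Taking brackets, we see that it is constant. Its mean is zero by bounded convergence, so it vanishes. Bounded convergence also gives the $L^2$ statement. The proof for $S_t^*$ is the same.
\end{proof}

Fix an embedding $e=(e_1,\dots,e_N):M\to\RR^N$, and use the metric $|v|^2=\sum de_i(v)^2$. For a non-zero tangent vector $v$, let $\ell_s(v)=\log(|D\varphi_sv|/|v|)$.

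\begin{lemma}\label{lyapunov} As $s\to\infty$, we have $\sup_v\EE|\ell_s(v)-\lambda s|^2=o(s^2)$.
\end{lemma}
\begin{proof}
By It\^o's formula, $\ell_s(v)$ is the sum of a martingale of variance $\mco(s)$ and of $\int_0^sA([D\varphi_uv])\,du$, where $A$ is a smooth function on the projective bundle $\PP(TM)$. The symplectic group acts transitively on projective space, so (H) implies that the induced diffusion on $\PP(TM)$ is hypoelliptic. Thus every stationary probability measure $\nu$ has a smooth density. It projects to $\mu$ by Lemma \ref{mixing}. By Oseledets' theorem, $\ell_s(v)/s\to\lambda$ almost surely for Lebesgue almost every $v$. Hence $\int A\,d\nu=\lambda$.

Limits of time averaged transition probabilities are stationary. So for any $\eta>0$ there is $s_0$ with
\[\Big|\EE\int_0^{s_0}\big(A([D\varphi_uv])-\lambda\big)\,du\Big|\le\eta s_0\quad\text{for all }v.\]
Cut $[0,s]$ into intervals of length $s_0$, and subtract from each piece of the integral its conditional expectation. This bounds the $L^2$ norm of $\ell_s(v)-\lambda s$ by $\eta s+\mco_\eta(\sqrt s)$.
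\end{proof}

\begin{remark}\label{positive} The positivity of $\lambda$ is classical. If $\lambda=0$, then all the exponents vanish. By the invariance principle \cite{ledrappier,baxendale}, a stationary measure on $\PP(TM)$ is then almost surely preserved by the flow. Its smooth density is therefore invariant under $\mfg$. This is impossible in the fiber over a hyperbolic critical point of an element of $\mfg$.
\end{remark}

\subsection{The quantum flow for bounded times}

A Toeplitz operator is a sequence $T_k(f(\cdot,k))+\mco(k^{-\infty})$, where $f(\cdot,k)$ has an asymptotic expansion in powers of $k^{-1}$. Its principal symbol $\sigma$ is the leading coefficient. We use the following facts \cite{BMS,charles}. Toeplitz operators form a $*$-algebra on which $\sigma$ is multiplicative. If $\sigma(A)=0$, then $kA$ is a Toeplitz operator. Moreover,
\[\Vert A\Vert\to\max|\sigma(A)|,\qquad\tr A\to\mu(\sigma(A)),\qquad\sigma(ik[A,B])=\{\sigma(A),\sigma(B)\},\]
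where the last identity fixes our convention for the bracket. Also, $T_k$ is unital and positive. It follows that every limit trace is a tracial state on $\mcc$, and that every sequence $(k_j,t_j)$ with $k_j\to\infty$ has a subsequence which defines one.

\begin{lemma}\label{egorov} Fix $s\ge0$ and $f_1,\dots,f_q\in C^\infty(M)$. Uniformly over multilinear forms $\Omega$ on $\End(\mch_k)$ with $|\Omega(A_1,\dots,A_q)|\le\prod\Vert A_i\Vert$,
\[\EE\,\Omega\big(U_s^*T_k(f_1)U_s,\dots,U_s^*T_k(f_q)U_s\big)=\EE\,\Omega\big(T_k(f_1\circ\varphi_s),\dots,T_k(f_q\circ\varphi_s)\big)+\mco(k^{-1}).\]
The same holds with $U_s^*$ in place of $U_s$ and $\psi_s$ in place of $\varphi_s$.
\end{lemma}
\begin{proof}
Extend $\partial_\alpha=i[X_\alpha,\cdot]$ to $\End(\mch_k)^{\otimes q}$ by the Leibniz rule, and let $\mcd=\partial_0+\frac12\sum_{\alpha\ge1}\partial_\alpha^2$. Then $e^{s\mcd}$ is the expectation of the conjugation by $U_s^*$ in all factors. It is a contraction for the projective tensor norm $\Vert\cdot\Vert_\pi$.

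For smooth $g$ and $j=1,2$ we have $\partial_\alpha^jT_k(g)-T_k(\xi_\alpha^jg)=\mco(k^{-1})$. By the uniform boundedness principle, the constant is controlled by some $C^r$ norm of $g$. Expanding $F\in C^\infty(M^q)$ in products of Laplace eigenfunctions, we obtain, for a larger $r$,
\[\Vert\mcd T_k^{\otimes q}F-T_k^{\otimes q}\mcl F\Vert_\pi\le Ck^{-1}\Vert F\Vert_{C^r}.\]
Apply Duhamel's formula with $F=S_u(f_1\otimes\dots\otimes f_q)$, $0\le u\le s$. For the second assertion, change the signs of $\partial_0$ and $\xi_0$.
\end{proof}

\begin{conclusion}\label{past} The set $\mcs_\beta$ has property (ii) of Theorem \ref{rigidity}.
\end{conclusion}
\begin{proof}
Suppose that $\tau$ arises along $(k_j,t_j)$. After passing to a subsequence, $(k_j,t_j-2s)$ defines some $\tau'\in\mcs_\beta$. Factor $U_{t_j}$ into three independent increments, of durations $s$, $t_j-2s$ and $s$. Apply Lemma \ref{egorov} to the last increment and the odd letters, and then to the first increment and the even letters. Dominated convergence gives $\tau(w)=\EE\,\tau'(w^s)$ for words with smooth letters, hence for all words.
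\end{proof}

\section{Proof of Theorem \ref{separation}}

We introduce an operator $Y$ on $\End(\mch_k)$ which measures the logarithm of the frequency of an observable. We then show that $Y$ grows with speed $\lambda$ as long as it is far from $0$ and from $\log k$.

\subsection{A calculus near the diagonal}

With the norm $\Vert\cdot\Vert_2$, the space $\End(\mch_k)$ is the quantum space of $M\times\overline M$. The Toeplitz operator with symbol $a(x)a'(y)$ acts by $B\mapsto T_k(a)BT_k(a')$. Let $\Psi^0$ be the algebra of Toeplitz operators of $M\times\overline M$, and let
\[\Psi^1=\{kA\ |\ A\in\Psi^0,\ \sigma(A)|_\Gamma=0\}\supset\Psi^0.\]
Let $\Psi^j$ be the span of the products of $j$ elements of $\Psi^1$. The operators $\ad X_\alpha$ and $D_i=\ad(kT_k(e_i))$ belong to $\Psi^1$.

The functions $e_i(x)-e_i(y)$ generate the ideal of $\Gamma$, and $\Gamma$ is Lagrangian. Therefore
\begin{equation}\label{relations}
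\begin{gathered}
\Psi^1=\Psi^0+\sum_i\Psi^0D_i,\\
[\Psi^1,\Psi^1]\subset\Psi^1,\qquad[\Psi^1,\Psi^0]\subset\Psi^0,\qquad[\Psi^0,\Psi^0]\subset k^{-1}\Psi^0.
\end{gathered}
\end{equation}
Define
\[\Delta=1+\sum_iD_i^2,\qquad Y=\tfrac12\log\Delta,\qquad\gamma(y)=\frac1{1+e^{2y}}.\]
For $r\in\RR$ we write $R=e^r$, and
\[G_r=\gamma(Y-r)=(1+R^{-2}\Delta)^{-1},\qquad g_r=G_r(1-G_r).\]
The index $r$ will often be omitted.

\begin{lemma}\label{elliptic} Let $A\in\Psi^j$ and $m\in\mathbb Z$. The operator $G^{(j-m)/2}R^{-j}AG^{m/2}$ is bounded uniformly in $k$ and $R\ge1$. In particular, $\Delta^{-1/2}A\Delta^{-1/2}$ is uniformly bounded if $A\in\Psi^2$.
\end{lemma}
\begin{proof}
For $m\ge0$, let $|B|_m^2$ be the sum of $\Vert D_{i_1}\cdots D_{i_l}B\Vert_2^2$ over all $l\le m$ and all indices. By (\ref{relations}), $|AB|_m\le C|B|_{m+j}$ for $A\in\Psi^j$. Also, for $m\ge1$,
\[\sum(D_{i_1}\cdots D_{i_m})^*D_{i_1}\cdots D_{i_m}-\Delta^m\in\Psi^{2m-1}.\]
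Hence $\big||B|_m^2-\Vert\Delta^{m/2}B\Vert_2^2\big|\le C|B|_m|B|_{m-1}$. By induction, $|B|_m$ is uniformly equivalent to $\Vert\Delta^{m/2}B\Vert_2$. Consequently $\Vert G^{-m/2}B\Vert_2^2$ is uniformly equivalent to $\sum_{l\le m}R^{-2l}|B|_l^2$. This proves the assertion for $j\in\{0,1\}$ and $m\ge j$. Adjoints give $m\le0$, and products give all $j$.
\end{proof}

For an operator $K$ on $\End(\mch_k)$, let $\Phi_s(K)=\EE\,\Ad(U_s)^*K\Ad(U_s)$. This is a positive unital semigroup. In this section $\partial_\alpha$ denotes $i[\ad X_\alpha,\cdot]$, so that the generator of $\Phi_s$ is again $\mcd=\partial_0+\frac12\sum_{\alpha\ge1}\partial_\alpha^2$. Each $\partial_\alpha$ preserves every $\Psi^j$.

\begin{lemma}\label{apriori} For $0\le u\le s$, all $k$ and all $r\in\RR$, we have $\pm(\Phi_uG_r-G_r)\le C_sg_r$.
\end{lemma}
\begin{proof}
We have $\partial_\alpha G=-G(R^{-2}\partial_\alpha\Delta)G$ and $g=G(R^{-2}\Delta)G$. Thus $\mcd G$ and $\mcd g$ are sums of terms
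\[G(R^{-2}A_1)G\cdots G(R^{-2}A_l)G,\qquad l\ge1,\quad A_i\in\Psi^2.\]
Write $A_i=\Delta^{1/2}A_i'\Delta^{1/2}$, with $A'_i$ bounded. Since $R^{-2}\Delta^{1/2}G\Delta^{1/2}\le1$ and $R^{-1}G\Delta^{1/2}=g^{1/2}$, each term equals $g^{1/2}A'g^{1/2}$ with $A'$ bounded. So $\pm\mcd G\le Cg$ and $\mcd g\le Cg$. The second inequality gives $\Phi_ug\le e^{Cu}g$, and it remains to integrate the first.
\end{proof}

Denote
\[\gamma_s^+(y)=\sup_v\EE\,\gamma(y+\ell_s(v)),\qquad\gamma_s^-(y)=\inf_v\EE\,\gamma(y+\ell_s(v)).\]

\begin{lemma}\label{symbol} Fix $s$. Along any sequence with $R\to\infty$ and $R/k\to0$,
\[\gamma_s^-(Y-r)-o(1)\le\Phi_sG_r\le\gamma_s^+(Y-r)+o(1).\]
\end{lemma}
\begin{proof}
We first attach symbols on $TM$ to the relevant operators. Let $\rho(x,v)=(1+|v|^2)^{-1}$. A \emph{monomial} is a product of factors of the following three kinds:
\begin{itemize}
\item $A\in\Psi^0$, with degree $0$ and symbol $\sigma(A)(x,x)$;
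\item $R^{-1}kA$, where $kA\in\Psi^1$, with degree $1$ and symbol $d\sigma(A)_{(x,x)}(v,0)$;
\item $G$, with degree $-2$ and symbol $\rho$.
\end{itemize}
Degrees add and symbols multiply. Let $\mcr$ be the $*$-algebra of linear combinations of monomials of negative degree. By Lemma \ref{elliptic}, each $K\in\mcr$ is bounded, and $K^*K\le CG$.

By (\ref{relations}) and the identity $[A,G]=G[R^{-2}\Delta,A]G$, exchanging two adjacent factors of a monomial of negative degree changes it by $\mco(R^{-1})$. Hence, modulo sequences which tend to zero in norm, $\mcr$ generates a commutative $C^*$-algebra. Let $\chi$ be one of its characters. Then $\chi(G)\ne0$, because $K^*K\le CG$.

The functional $A\mapsto\chi(AG)/\chi(G)$ on $\Psi^0$ is multiplicative and kills $k^{-1}\Psi^0$. So it is the evaluation of $\sigma(A)$ at a point of $M\times M$. If $\sigma(A)|_\Gamma=0$, then $AG=\frac Rk(R^{-1}kA)G\to0$. The point is therefore of the form $(x,x)$.

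Next consider $kA\mapsto\chi(R^{-1}kAG)/\chi(G)$ on $\Psi^1$. It kills $\Psi^0$, since $R\to\infty$. So it defines a real linear functional $l$ on the ideal of $\Gamma$, and $l(h'h)=h'(x,x)l(h)$ for all smooth $h'$. Such a functional has the form $l(h)=dh_{(x,x)}(v,0)$ for some $v\in T_xM$. Finally, $G=G^2+R^{-2}\Delta G^2$ gives $\chi(G)=\rho(x,v)$.

Thus $\chi$ is the evaluation of the symbol at $(x,v)$. It follows that $\limsup\Vert K\Vert$ is at most the supremum of the modulus of the symbol of $K$, for every $K\in\mcr$. By the Stone--Weierstrass theorem, there is a $*$-homomorphism $\mathrm{Op}$ from $C_0(TM)$ to our $C^*$-algebra which sends the symbol of each $K\in\mcr$ to the class of $K$.

We now turn to the dynamics. Each $\partial_\alpha$ preserves $\mcr$. It acts on symbols as the tangent lift of $\xi_\alpha$, as one checks on the three kinds of factors. Hence $\mcd$ acts on symbols as the generator $\tilde\mcl$ of the tangent flow. Let
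\[\rho_u(x,v)=\EE(1+|D\varphi_uv|^2)^{-1},\qquad\text{so that}\quad\partial_u\rho_u=\tilde\mcl\rho_u.\]
The quotient $\rho_u/\rho$ extends smoothly to the closed manifold $\PP(TM\oplus\RR)$, and so do the coefficients of $\rho^{-1}\tilde\mcl\rho$. The functions
\[e_i,\qquad\rho,\qquad\rho\,de_i(v),\qquad\rho\,de_i(v)\,de_j(v)\]
embed this manifold in a Euclidean space, and they are symbols of monomials of degree at most $0$. Approximate $\rho_u/\rho$ in $C^2$, jointly in all variables, by polynomials in $u$ and in these functions. We obtain a polynomial path $K(u)\in\mcr$, $0\le u\le s$, such that the symbol of $K(u)$ is uniformly close to $\rho_u$, and the symbol of $K'(u)-\mcd K(u)$ is uniformly small.

Since $\Phi_u$ is a contraction, Duhamel's formula shows that the class of $\Phi_sG$ is $\mathrm{Op}(\rho_s)$. Now $\gamma_s^-(\log|v|)\le\rho_s\le\gamma_s^+(\log|v|)$. The two bounds are continuous functions of $\rho$, so $\mathrm{Op}$ maps them to the classes of $\gamma_s^\pm(Y-r)$. The lemma follows from the positivity of $\mathrm{Op}$.
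\end{proof}

\subsection{The growth of the frequency}

We need to iterate about $\log k$ times, and the errors in Lemma \ref{symbol} cannot simply be added. We absorb them in the slope of a slowly varying test function. For $\varepsilon>0$, denote
\[\kappa(y)=\tfrac\varepsilon2e^{-\varepsilon|y|},\qquad h=\kappa*\gamma,\qquad H_z=h(Y-z)=\int\kappa(r-z)G_r\,dr.\]
The function $h$ decreases from $1$ to $0$, and $h(0)=\frac12$. So $H_z$ increases with $z$.

\begin{claim}\label{drift} For every $\eta>0$ there are $s,\varepsilon,C>0$ such that, for $0\le z\le\log k$,
\[H_{z-(\lambda+\eta)s}-\err(z)\le\Phi_sH_z\le H_{z-(\lambda-\eta)s}+\err(z),\]
where $\err(z)=C\big(e^{-\varepsilon z}+e^{-\varepsilon(\log k-z)}\big)$.
\end{claim}
\begin{proof}
We prove the upper bound. The lower bound is obtained in the same way from $\gamma_s^-$.

The moment bounds on $D\varphi_s^{\pm1}$ give $|\gamma_s^+(y)-\gamma(y)|\le C_se^{-2|y|}$. Let $Z$ be a random variable, independent of the flow, with $\PP(Z\ge y)=\gamma(y)$. Then $\EE\,\gamma(y+\ell_s(v))=\PP(Z-\ell_s(v)\ge y)$. By Lemma \ref{lyapunov} and Chebyshev's inequality,
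\[|\gamma_s^+(y)-\mathbf 1_{y\le-\lambda s}|\le\min\Big(1,\frac{o(s^2)}{(y+\lambda s)^2}\Big).\]
Hence $\int(\gamma_s^+-\gamma)=-\lambda s+o(s)$. Put $\zeta(y)=\gamma_s^+(y)-\gamma(y)+e^{-|y|}$, and fix $s$ so large that $\int\zeta<-(\lambda-\eta)s$.

Let $K=\Phi_sG_r-\gamma_s^+(Y-r)$. By Lemma \ref{apriori}, $\pm K\le Cg$, so that $g^{-1/4}Kg^{-1/4}=g^{1/4}K'g^{1/4}$ with $\Vert K'\Vert\le C$. Up to an error $\mco(\delta^{1/4})$, this operator equals its compression to the spectral subspace $\{g\ge\delta\}$. By Lemma \ref{symbol}, the compression is at most $\delta^{-1/2}o(1)$ when $r$ and $\log k-r$ tend to infinity. Fixing a small $\delta$, we find $r_0$ such that $K\le g^{1/2}\le e^{-|Y-r|}$ whenever $r$ and $\log k-r$ are at least $r_0$. That is,
\[\Phi_sG_r-G_r\le\zeta(Y-r)\qquad\text{for }r_0\le r\le\log k-r_0.\]
For the remaining $r$, both sides are uniformly bounded. Integrating against $\kappa(r-z)$, we get
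\[\Phi_sH_z-H_z\le(\kappa*\zeta)(Y-z)+\err(z).\]

We have $|\kappa(y-y')/\kappa(y)-1|\le\varepsilon|y'|e^{\varepsilon|y'|}$. So any fixed function $\zeta'=\mco(e^{-|y|})$ satisfies
\[\kappa*\zeta'=\Big(\int\zeta'+\mco(\varepsilon)\Big)\kappa\]
uniformly on $\RR$. Apply this to $\zeta$, and to $\gamma(\cdot+(\lambda-\eta)s)-\gamma$, whose integral is $-(\lambda-\eta)s$. For small $\varepsilon$ we obtain $\kappa*\zeta\le h(\cdot+(\lambda-\eta)s)-h$, which proves the upper bound.
\end{proof}

\subsection{From the frequency to the measure $\mu_{\tau,b}$}

Normalize $\Vert b\Vert_{L^2}=1$. Let $B_t=U_tT_k(b)U_t^*$, and
\[u_k(t,z)=\EE\langle H_zB_t,B_t\rangle=\langle\Phi_t(H_z)B_0,B_0\rangle.\]
For large $k$ we have $\Vert B_0\Vert_2^2\le2$, so Claim \ref{drift} yields
\begin{equation}\label{step}
u_k(t,z-(\lambda+\eta)s)-2\err(z)\le u_k(t+s,z)\le u_k(t,z-(\lambda-\eta)s)+2\err(z).
\end{equation}
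Lemma \ref{apriori} gives, for $0\le s'\le s$,
\begin{equation}\label{short}
\Phi_{s'}H_z\le CH_z,\qquad\Phi_{s'}(1-H_z)\le C(1-H_z).
\end{equation}
The operator $k^{-2}\Delta$ is a Toeplitz operator with principal symbol $|e(x)-e(y)|^2$. Therefore, along a sequence which defines a limit trace $\tau$, and for fixed $c>0$,
\begin{equation}\label{top}
u_k(t,\log k-c)\to\int h\big(c+\log|e(x)-e(y)|\big)\,d\mu_{\tau,b}.
\end{equation}
The integrand is continuous, and equals $1$ on $\Gamma$.

\begin{lemma}\label{escape} If $b$ is centered and $z$ is fixed, then $\lim_{t\to\infty}\lim_{k\to\infty}u_k(t,z)=0$.
\end{lemma}
\begin{proof}
Let $\Delta_0=1-\sum_i\{e_i,\cdot\}^2$. This is an elliptic self-adjoint operator on $M$, and $\Delta T_k(f)=T_k(\Delta_0f)+\mco(k^{-1})$ for smooth $f$. Applying this to $(1+R^{-2}\Delta_0)^{-1}f$ and integrating over $r$, we get
\[\langle H_zT_k(f),T_k(f)\rangle\to\big\langle h(\tfrac12\log\Delta_0-z)f,f\big\rangle.\]
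Let $f_i$ be an orthonormal eigenbasis of $\Delta_0$, and let $h_i\to0$ be the corresponding eigenvalues of the operator on the right. By Lemma \ref{egorov},
\[\lim_{k\to\infty}u_k(t,z)=\sum_ih_i\,\EE|\langle b\circ\psi_t,f_i\rangle|^2.\]
The expectations add up to $1$. Each of them equals $\langle S_t^*(b\otimes\bar b),f_i\otimes\bar f_i\rangle$, and so tends to $0$ by Lemma \ref{mixing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{separation}]
(a) Choose $\eta$ with $(\lambda+\eta)\limsup t/\log k<1$, and write $t=s'+ls$, where $l$ is an integer and $0\le s'<s$. Apply the lower bound in (\ref{step}) $l$ times, starting from $\log k-c$. We reach a level $z$ which tends to infinity with $k$. The errors form two geometric series, so
\[u_k(t,\log k-c)\ge u_k(s',z)-Ce^{-\varepsilon c}-o(1).\]
Since $\langle\Delta B_0,B_0\rangle=\mco(1)$, we have $\langle(1-H_z)B_0,B_0\rangle\to0$. Then $u_k(s',z)\to1$ by (\ref{short}). So the integral in (\ref{top}) is at least $1-Ce^{-\varepsilon c}$. Letting $c\to\infty$ gives $\mu_{\tau,b}(\Gamma)=1$, which is the total mass.

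(b) Choose $\eta$ with $(\lambda-\eta)\beta>1$. Fix $c>0$ and $t_0>0$, and write $t=t_0+s'+ls$ with $0\le s'<s$. For large $k$ there are levels
\[c=z_0\le z_1\le\dots\le z_l=\log k-c,\qquad z_{i+1}-z_i\le(\lambda-\eta)s.\]
We choose them to rise at the maximal rate to $\frac12\log k$, to wait there, and then to rise at the maximal rate again. The upper bound in (\ref{step}), the monotonicity in $z$ and (\ref{short}) give
\[u_k(t,\log k-c)\le Cu_k(t_0,c)+Ce^{-\varepsilon c}+Clk^{-\varepsilon/2}.\]
The last term tends to $0$, since $l=k^{o(1)}$. Let $k\to\infty$ and then $t_0\to\infty$. By Lemma \ref{escape}, the integral in (\ref{top}) is at most $Ce^{-\varepsilon c}$, where $C,\varepsilon$ do not depend on $b$ or $\tau$. The integrand is at least $\frac12$ where $|e(x)-e(y)|\le e^{-c}$. This proves (b).
\end{proof}

\section{Proof of Theorem \ref{rigidity}}

We use induction on the length of words. Fix $m\ge3$, and assume that every $\tau\in\mcs$ agrees with $\tau_*$ on words with at most $2m-2$ letters. In this section, $C$ denotes constants which depend only on $M$ and $m$, and \emph{bounded} means bounded by such a constant. We write $\Vert w\Vert_\tau^2=\tau(w^*w)$.

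For $\tau\in\mcs$ and $\bff=f_1\otimes\dots\otimes f_{2m}$, let
\[\Lambda_\tau(\bff)=(\tau-\tau_*)(f_1\cdots f_{2m}).\]
Positions are counted modulo $2m$, and the positions $i$, $i+m$ are called \emph{antipodal}. We must show that $\Lambda_\tau=0$. Two observations will be used repeatedly.
\begin{itemize}
\item If some letter is constant, then its two neighbors merge, and $\Lambda_\tau(\bff)=0$. So any letters may be centered without changing $\Lambda_\tau(\bff)$.
\item We have $|\Lambda_\tau(\bff)|\le2\prod\Vert f_i\Vert_\infty$. Suppose that the letters outside a set $I$ of positions are fixed and bounded. By expansion in Laplace eigenfunctions, $\Lambda_\tau$ extends to a functional on $C^\infty(M^I)$ which is at most $C\Vert\cdot\Vert_{C^r}$, where $r$ depends only on $M$ and $m$.
\end{itemize}
By the second observation and Lemma \ref{mixing}, the flow removes the contribution of distinct points. The work lies in estimating the contribution of points which nearly coincide.

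\subsection{Cutoffs near the diagonals}

\begin{definition} An \emph{$\varepsilon$-kernel} is a finite sum $\theta=\sum_\nu\alpha_\nu\otimes\beta_\nu$ of the following kind. The functions $\alpha_\nu,\beta_\nu$ are bounded and compactly supported in an open set $O_\nu$ with $\mu(O_\nu)\le\varepsilon$, and the cover $\{O_\nu\}$ has bounded multiplicity.
\end{definition}

For every $\varepsilon>0$ there is a real smooth $\varepsilon$-kernel which equals $1$ near $\Gamma$. Indeed, let $\alpha_\nu$ be a partition of unity subordinate to small balls, and let $\beta_\nu=1$ near the support of $\alpha_\nu$. The square of an $\varepsilon$-kernel is again an $\varepsilon$-kernel. We write $\theta_{ij}$ for the function $\theta(x_i,x_j)$ on $M^{2m}$.

Let $w$ be a reduced word of odd length with bounded letters. Put $\theta[w]=\sum\alpha_\nu w\beta_\nu$, where $\alpha_\nu,\beta_\nu$ are placed in the copy of $C(M)$ which does not contain the end letters of $w$. By freeness,
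\begin{equation}\label{pinchfree}
\Vert\theta[w]\Vert_{\tau_*}=\Vert\theta\Vert_{L^2(\mu\otimes\mu)}\Vert w\Vert_{\tau_*}\le C\sqrt\varepsilon.
\end{equation}
If $w$ has $l$ letters, then $\Vert\theta[w]\Vert_\tau^2$ is a sum of traces of words with $2l+2$ letters. So the induction hypothesis gives
\begin{equation}\label{pinch}
\Vert\theta[w]\Vert_\tau\le C\sqrt\varepsilon\qquad\text{for }\tau\in\mcs,\ l\le m-2.
\end{equation}

Let $\theta$ be a real smooth $\varepsilon$-kernel which equals $1$ near $\Gamma$, and let $I$ be a set of positions. The function $\Theta=\prod(1-\theta_{ij})$, where the product is over $i<j$ in $I$, has compact support among the tuples of distinct points. Telescoping the product gives
\begin{equation}\label{telescope}
1=\Theta+\sum_{i<j\text{ in }I}\theta_{ij}\,\Xi^{ij},
\end{equation}
where $\Xi^{ij}$ is a product of factors $1-\theta_{i'j'}$ and of a sign. Note that $\theta$ is the average of $(\sum\epsilon_\nu\alpha_\nu)\otimes(\sum\epsilon_\nu\beta_\nu)$ over all signs $\epsilon_\nu=\pm1$. Hence each $\Xi^{ij}$ is a finite linear combination of elementary tensors with bounded smooth letters, and the sum of the moduli of the coefficients is bounded. The bounds do not depend on $\varepsilon$.

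\subsection{Coinciding points}

In the next two lemmas, $\tau\in\mcs$ is arbitrary and $\bff$ is any elementary tensor with bounded letters.

\begin{lemma}\label{near} Let $i\ne j$ be positions of the same parity which are not antipodal. If $\theta$ is an $\varepsilon$-kernel, then $|\Lambda_\tau(\theta_{ij}\bff)|\le C\sqrt\varepsilon$.
\end{lemma}
\begin{proof}
The shorter arc between $i$ and $j$ contains an odd number $l\le m-2$ of letters. Center them, and let $w$ be their product. After exchanging $\alpha_\nu$ and $\beta_\nu$ if necessary, $\Lambda_\tau(\theta_{ij}\bff)=(\tau-\tau_*)(\theta[w]w')$ with $w'$ bounded. Apply (\ref{pinchfree}) and (\ref{pinch}).
\end{proof}

When $m$ is even, antipodal positions have the same parity, and the induction hypothesis does not cover them. We first treat two antipodal pairs together.

\begin{lemma}\label{cross} Let $m$ be even, and let $0<l<m$ with $l\ne\frac m2$. Let $\theta$ be an $\varepsilon$-kernel with $N_\theta$ terms, and let $\theta'$ be an $\varepsilon'$-kernel. Then
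\[|\Lambda_\tau(\theta_{0,m}\,\theta'_{l,l+m}\,\bff)|\le C\big(\varepsilon+N_\theta\sqrt{\varepsilon'}\big)^{1/2}.\]
\end{lemma}
\begin{proof}
Absorb the letters at the four marked positions into the kernels, and center all the other letters. It suffices to bound, for $\varrho\in\{\tau,\tau_*\}$, the sum
\[\sum_{\nu,\nu'}\varrho\big(\alpha_\nu w_1\alpha'_{\nu'}w_2\beta_\nu w_3\beta'_{\nu'}w_4\big).\]
The words $w_1,w_2$ have $l-1$ and $m-l-1$ letters, and may be empty. Assume $l<\frac m2$. In the other case, $w_2$ and $\beta_\nu$ take the roles of $w_1$ and $\alpha_\nu$ below.

Choose $p_\nu\in C_c(O_\nu)$ with $0\le p_\nu\le1$ and $p_\nu=1$ on the supports of $\alpha_\nu,\beta_\nu$. By the Cauchy--Schwarz inequality, the square of the modulus of the sum is at most
\[\sum_{\nu,\nu'}\Vert\alpha_\nu w_1\alpha'_{\nu'}w_2\beta_\nu\Vert_\varrho^2\ \cdot\ \sum_{\nu,\nu'}\Vert p_\nu w_3\beta'_{\nu'}w_4p_\nu\Vert_\varrho^2.\]
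The second factor is bounded, since $\sum p_\nu^2$ and $\sum|\beta'_{\nu'}|^2$ are bounded. The first factor equals
\[\sum_\nu\varrho\big(Z_\nu\,w_2|\beta_\nu|^2w_2^*\big),\qquad\text{where}\quad Z_\nu=\sum_{\nu'}\overline{\alpha'_{\nu'}}\,w_1^*|\alpha_\nu|^2w_1\,\alpha'_{\nu'}.\]
Split $|\alpha_\nu|^2$ into its mean and its centered part, and split $Z_\nu=Z_\nu'+Z_\nu''$ accordingly.

The mean is at most $C\varepsilon$, so $0\le Z'_\nu\le C\varepsilon$. As $\sum|\beta_\nu|^2$ is bounded, the $Z_\nu'$ contribute at most $C\varepsilon$ in total. The element $Z''_\nu$ is an $\varepsilon'$-kernel applied to a reduced word with $2l-1\le m-3$ letters. Hence $\Vert Z_\nu''\Vert_\varrho\le C\sqrt{\varepsilon'}$ by (\ref{pinchfree}) and (\ref{pinch}). These terms contribute at most $CN_\theta\sqrt{\varepsilon'}$.
\end{proof}

From now on, fix $\bff$ with smooth centered letters of modulus at most $1$. Let $\bff^s$ be the random tensor obtained by composing the odd letters with $\varphi_s$ and the even letters with $\psi_s$. Denote its letters by $f_i^s$.

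\begin{lemma}\label{antipodal} Let $m$ be even. Let $\theta$ be a real smooth $\varepsilon$-kernel, with $\varepsilon\le1$, and let $\bfu$ be an elementary tensor with bounded smooth letters $u_j$. Then for every position $i$,
\[\limsup_{s\to\infty}\ \sup_{\tau\in\mcs}\ \EE\,|\Lambda_\tau(\theta_{i,i+m}\,\bfu\,\bff^s)|\le C\varepsilon^{1/4}.\]
\end{lemma}
\begin{proof}
The two parities play symmetric roles, so assume $i=0$. Let $g_j=u_jf_j^s$, and let $w$ be the product of the centered parts of $g_1,\dots,g_{m-1}$. As in Lemma \ref{near},
\[|\Lambda_\tau(\theta_{0,m}\bfu\bff^s)|\le C\Vert\theta[w]\Vert_\tau+C\sqrt\varepsilon.\]
Let $\bfg$ have the letters $1,g_1,\dots,g_{m-1},1,\bar g_{m-1},\dots,\bar g_1$ at the positions $0,\dots,2m-1$. Centering does not affect $\Lambda_\tau$, so
\[\Vert\theta[w]\Vert_\tau^2=\Vert\theta[w]\Vert_{\tau_*}^2+\Lambda_\tau(\theta_{0,m}^2\,\bfg).\]
By (\ref{pinchfree}) and Jensen's inequality, it is enough to prove that
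\begin{equation}\label{goal}
\limsup_{s\to\infty}\ \sup_{\tau\in\mcs}\ |\EE\,\Lambda_\tau(\theta_{0,m}^2\,\bfg)|\le C\sqrt\varepsilon.
\end{equation}

Let $I$ consist of the positions, other than $0$ and $m$, whose parity differs from that of $\frac m2$. It contains $\frac m2\pm1$, since $m\ge4$. Insert the decomposition (\ref{telescope}) for this set and for an $\varepsilon'$-kernel $\theta'$.

The letters in $I$ are moved by one of the two flows, and the other non-constant letters of $\bfg$ are moved by the other flow. Condition on the latter. In the term containing $\Theta$, the expectation then produces $S_sF$ or $S_s^*F$, where $F$ is a tensor product of centered functions. It is multiplied by fixed smooth functions, one of which is $\Theta$. By Lemma \ref{mixing}, this term tends to $0$ as $s\to\infty$, uniformly in $\tau$.

Each remaining term contains a factor $\theta'_{jj'}$ with $j,j'\in I$. If $j,j'$ are not antipodal, apply Lemma \ref{near} to each summand of $\theta^2$ separately. This gives the bound $CN_\theta^2\sqrt{\varepsilon'}$. If they are antipodal, then neither of them is $\frac m2$, by the choice of $I$. Lemma \ref{cross} gives the bound $C(\varepsilon+N_\theta^2\sqrt{\varepsilon'})^{1/2}$. Letting $\varepsilon'\to0$, we obtain (\ref{goal}).
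\end{proof}

\subsection{The induction step}

Let $\tau\in\mcs$. The flows preserve $\mu$, so $\tau_*(w^s)=\tau_*(w)$. By property (ii), for every $s$ there is $\tau'\in\mcs$ with
\[\Lambda_\tau(\bff)=\EE\,\Lambda_{\tau'}(\bff^s).\]
Insert (\ref{telescope}) on the right, for an $\varepsilon$-kernel and for the set $I$ of all odd positions. Averaging first over $\varphi_s$, we see from Lemma \ref{mixing} that the term containing $\Theta$ tends to $0$ as $s\to\infty$, uniformly in $\tau'$. The other terms are covered by Lemmas \ref{near} and \ref{antipodal}. Hence $|\Lambda_\tau(\bff)|\le C\varepsilon^{1/4}$ for all $\varepsilon\le1$, so that $\Lambda_\tau(\bff)=0$.

By centering, scaling and density, $\Lambda_\tau=0$. Property (i) starts the induction, and Theorem \ref{rigidity} is proved.

\section{Proof of Theorem \ref{main}}

By density, we may assume that all letters are smooth.

\subsection{Before the Ehrenfest time}

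Let $B_t=U_tT_k(b)U_t^*$ as above. For any limit trace $\tau$ along a subsequence of $(k,t_k)$, Theorem \ref{separation}(a) gives
\[\Vert ab-ba\Vert_\tau^2=\int|a(x)-a(y)|^2\,d\mu_{\tau,b}=0.\]
Hence $\EE\Vert[T_k(a),B_{t_k}]\Vert_2^2\to0$. We may therefore reorder the letters of any word. It remains to show that $\tr(T_k(a)B_{t_k})\to0$ in probability when $a$ is centered.

Apply Lemma \ref{egorov} to the last increment of $U_{t_k}$, of fixed duration $s$. Then use the Cauchy--Schwarz inequality in $\End(\mch_k)^{\otimes2}$. This gives
\[\limsup_{k\to\infty}\EE|\tr(T_k(a)B_{t_k})|^2\le\Vert S_s(a\otimes\bar a)\Vert_{L^2}\,\Vert b\Vert_{L^2}^2.\]
The right side tends to $0$ as $s\to\infty$, by Lemma \ref{mixing}. This proves (a).

\subsection{After the Ehrenfest time}

Fix $\beta$ with $\frac1\lambda<\beta\le\liminf t_k/\log k$. The set $\mcs_\beta$ has property (ii) by Conclusion \ref{past}. We verify property (i).

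Let $\tau\in\mcs_\beta$, and let $\tau'$ be as in (ii). Then $\tau(ab)=\tau'(S_sa\cdot S_s^*b)$. Letting $s\to\infty$ and using Lemma \ref{mixing} with $q=1$, we get $\tau(ab)=\mu(a)\mu(b)$. Now let $b$ be centered. Then
\[\tau(a\,b\,a'\,\bar b)=\EE\int S_s(a\otimes a')\,d\mu_{\tau',\,b\circ\psi_s}.\]
The integrand is bounded, and it tends to $\mu(a)\mu(a')$ locally uniformly off $\Gamma$. The measures have mass $\Vert b\Vert_{L^2}^2$. By Theorem \ref{separation}(b), their mass near $\Gamma$ is small, uniformly in $s$. Therefore
\[\tau(a\,b\,a'\,\bar b)=\mu(a)\mu(a')\Vert b\Vert_{L^2}^2=\tau_*(a\,b\,a'\,\bar b).\]
Polarization in $b$, together with the formula for $\tau(ab)$, gives (i). By Theorem \ref{rigidity}, $\mcs_\beta=\{\tau_*\}$. So $\EE\,\tau_{k,t_k}(w)\to\tau_*(w)$ for every word $w$.

The random functionals $\tau_{k,t_k}$ take values in a compact metrizable space. Any subsequential limit in law is a random tracial state on $\mcc$ with barycenter $\tau_*$. The von Neumann algebra of $\tau_*$ is $L^\infty(M)*L^\infty(M)\cong L(\mathbb F_2)$, which is a factor \cite{VDN}. So $\tau_*$ is an extreme tracial state, and the random limit equals $\tau_*$ almost surely. This proves (b).

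\begin{proof}[Proof of Conclusion \ref{angles}]
For continuous $\phi$ we have $\phi(T_k(a))=T_k(\phi\circ a)+o(1)$. Approximate $\mathbf 1_I$ from above and below by continuous functions with values in $[0,1]$. Since $\mu(a\in\partial I)=0$, the projection $P$ is approximated in $\Vert\cdot\Vert_2$ by operators $T_k(\phi\circ a)$ of norm at most $1$. The same holds for $Q$. By Theorem \ref{main}, the joint moments of $P$ and $U_{t_k}QU_{t_k}^*$ converge in probability to those of two projections with traces $p,q$. These are independent and commuting in case (a), and free in case (b). The law of the compression of one free projection by another is the stated Jacobi law \cite{collins}.
\end{proof}

\section{Concluding remarks}

\subsection{The scope of the results}

The noise enters through Lemmas \ref{mixing} and \ref{lyapunov}, and through the independence of the increments of $U_t$. Our proof does not apply to deterministic chaotic flows. For those, the questions of the introduction remain open.

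The assumption $t_k=k^{o(1)}$ is used only to control the waiting period in the proof of Theorem \ref{separation}(b). We expect that it can be removed.

Theorem \ref{main} concerns normalized traces, so it does not detect a vanishing proportion of the principal angles. In \cite{S1}, the operator norm of a polynomial in two spin projections is shown to tend to its largest possible value, which can exceed the limit for random projections. We do not determine the time at which this difference in norms disappears.

\subsection{A conjecture}

Theorem \ref{main} suggests a description of the joint behavior of observables at several times.

\begin{conjecture} Let $0\le\beta_1<\dots<\beta_q$, where no difference $\beta_j-\beta_i$ equals $\frac1\lambda$, and let $t_i=\beta_i\log k$. Then the families $U_{t_i}^*T_k(C(M))U_{t_i}$ converge jointly in distribution to a graph product of $q$ copies of $(C(M),\mu)$. Two copies commute exactly when $|\beta_i-\beta_j|<\frac1\lambda$.
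\end{conjecture}

The case $q=2$ is Theorem \ref{main}. For $q\ge3$ our argument does not apply directly. The flow near an intermediate time also moves all the later observables, so property (ii) is available only for the first and the last copy.

\end{document}
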